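\documentclass[10pt, a4paper]{amsart}

\usepackage[T1]{fontenc}
\usepackage{mathrsfs, amsmath, amsthm, amssymb}
\usepackage[linktocpage]{hyperref}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dlog}{dlog}

\newcommand{\ca}[1]{\mathscr{#1}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\defl}{\mathrel{\mathop:}=}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}

\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{notation}[thm]{Notation}

\newtheoremstyle{citing}{}{}{\itshape}{}{\bfseries}{.}{ }{\thmnote{#3}}
\theoremstyle{citing}
\newtheorem*{cit}{}

\newtheoremstyle{citingdfn}{}{}{}{}{\bfseries}{.}{ }{\thmnote{#3}}
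\theoremstyle{citingdfn}
\newtheorem*{question*}{}

\numberwithin{equation}{section}

\title{Cyclotomic quadrics and the failure of Bloch's formula}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that Bloch's formula $H^n(X,\ca{K}_n) \cong \CH^n(X)$ is false for regular schemes of finite type over $\Z$, in every codimension $n \geq 3$. In codimension $4$ it also fails for a regular projective scheme over a discrete valuation ring.

We further show that, in every positive residue characteristic, the Gersten complex of a regular local ring can fail to be exact at the term of any prescribed codimension. Injectivity into the $K$-theory of the fraction field already fails for $K_3$ and $K_3^M$ in dimension two, and $K$-cohomology of regular rings is not homotopy invariant.

All these examples come from one explicit element of $K_3$ of the ring $\Z[u^{\pm},x,y] \slash (xy-\Phi_q(u))$, where $\Phi_q$ is a cyclotomic polynomial. A similar quadric carries a nonzero Witt class of symmetric bilinear forms which vanishes over the fraction field.
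\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{section:introduction}

Let $F$ be a functor on commutative rings and let $R$ be a regular local ring. Much of algebraic $K$-theory rests on comparing $F(R)$ with $F(R[t])$ and with $F(\Frac R)$. The usual tools for this are geometric, and they need $R$ to be a limit of smooth algebras over a field or a discrete valuation ring. For instance, Sch\"appi's axiomatic form of the Lindel--Popescu theorem \cite[Theorem~1.6]{SCHAEPPI} applies to a large class of functors, but only to unramified rings. One would like to know which of the standard theorems survive for \emph{ramified} regular local rings, those of mixed characteristic $(0,p)$ with $p \in \m^2$.

A second theme of \cite{SCHAEPPI} is the low-dimensional $K$-theory of the rings
\[
A[x,y] \slash (xy-\alpha) \quad \text{and} \quad A[x_i,y_i] \slash (\textstyle\sum_i x_i y_i-\alpha).
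\]
The rings studied there are singular. If we instead take $A=\Z[u^{\pm}]$ and let $\alpha$ be a cyclotomic polynomial, then we obtain ramified regular rings. In this article we use the higher $K$-groups of these quadrics to answer two classical questions.

For a regular noetherian scheme $X$, write $X^{(j)}$ for the set of points of codimension $j$. The \emph{Gersten complex} $G_n^{\bullet}(X)$ is
\[
\bigoplus_{\xi \in X^{(0)}} K_n\bigl(k(\xi)\bigr) \rightarrow \bigoplus_{\xi \in X^{(1)}} K_{n-1}\bigl(k(\xi)\bigr) \rightarrow \cdots \rightarrow \bigoplus_{\xi \in X^{(n)}} K_0\bigl(k(\xi)\bigr),
\]
and its last cohomology group is the Chow group $\CH^n(X)$. Sheafifying gives a complex of flasque sheaves which receives a map from the Zariski sheaf $\ca{K}_n$ associated to $K_n$. We thus have a canonical homomorphism $H^n(X,\ca{K}_n) \rightarrow \CH^n(X)$.

\begin{question*}[Question~1]
Does Bloch's formula hold for all regular schemes? That is, is $H^n(X,\ca{K}_n) \rightarrow \CH^n(X)$ always an isomorphism?
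\end{question*}

For smooth varieties over a field, the answer is yes by Bloch \cite{BLOCH} (for $n=2$) and Quillen \cite[\S 7, Theorem~5.19]{QUILLEN}. In general, a positive answer would give an integral intersection product on the Chow groups of regular arithmetic schemes, see \cite{GILLET}. It would follow from Gersten's conjecture \cite{GERSTEN}, which predicts the answer ``all of them'' to the next question.

\begin{question*}[Question~2]
At which terms is the complex $0 \rightarrow K_n(R) \rightarrow G_n^{\bullet}(\Spec R)$ exact for all regular local rings $R$?
\end{question*}

The complex is exact if $R$ contains a field, by Quillen \cite[\S 7, Theorem~5.11]{QUILLEN} and Panin \cite{PANIN}. Gillet and Levine \cite{GILLET_LEVINE} reduced the case of smooth algebras over a discrete valuation ring to that of discrete valuation rings. Van der Kallen \cite{VAN_DER_KALLEN} proved injectivity for $K_2$ in dimension two, and Kerz \cite{KERZ} proved the analogue of the conjecture for Milnor $K$-theory of rings containing an infinite field.

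In the ramified case, Feld \cite{FELD} recently showed that injectivity fails with finite coefficients. A preprint of OpenAI \cite{OPENAI} then gave an integral counterexample: a two-dimensional regular local ring of mixed characteristic $(0,5)$ for which $K_5(R) \rightarrow K_5(\Frac R)$ is not injective. This does not decide Question~1, since a kernel concentrated at a closed point has no higher cohomology. Our main result shows that the answer to Question~1 is negative.

\begin{thm}\label{thm:Bloch}
Let $n \geq 3$.
\begin{enumerate}
\item[(i)] There is a regular quasi-affine scheme $X$ of finite type over $\Z$ such that $H^n(X,\ca{K}_n) \rightarrow \CH^n(X)$ is not injective.
\item[(ii)] There is a regular scheme $X$, essentially of finite type over $\Z$, with $\CH^n(X)=0$ and $H^n(X,\ca{K}_n) \neq 0$.
\item[(iii)] There is a regular scheme $X$, projective and flat over a discrete valuation ring, such that $H^4(X,\ca{K}_4) \rightarrow \CH^4(X)$ is not injective.
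\end{enumerate}
\end{thm}

The construction also gives regular schemes with $H^a(X,\ca{K}_n) \neq 0$ for any prescribed $a>n$, see Proposition~\ref{prop:Cech_class}. Concerning Question~2, we show that there is no codimension in which exactness always holds.

\begin{thm}\label{thm:Gersten}
Let $p$ be any prime.
\begin{enumerate}
\item[(i)] For each $n \geq 3$, there is a two-dimensional regular local ring $R$ of mixed characteristic $(0,p)$ such that neither $K_n(R) \rightarrow K_n(\Frac R)$ nor $K_n^M(R) \rightarrow K_n^M(\Frac R)$ is injective.
\item[(ii)] For each $j \geq 0$, there is a regular local ring $R$ of mixed characteristic $(0,p)$ and dimension $2j+5$ such that $K_{j+4}(R) \rightarrow G_{j+4}^{\bullet}(\Spec R)$ is not exact at the term of codimension $j$.
\end{enumerate}
\end{thm}

By van der Kallen's theorem, the degree $n=3$ in Part~(i) is the lowest possible one for two-dimensional rings. The case $j=0$ of Part~(ii) is a failure of purity: there is an element of $K_4(\Frac R)$ which is unramified at all primes of height one but does not come from $K_4(R)$.

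The comparison of $F(R)$ with $F(R[t])$ breaks down as well. Homotopy invariance of $K$-cohomology holds in the presence of Gersten's conjecture \cite{SHERMAN}, but not for all regular rings.

\begin{thm}\label{thm:homotopy_invariance}
For each prime $p$, there is a three-dimensional regular local ring $R$ of mixed characteristic $(0,p)$ such that
\[
H^0(\Spec R,\ca{K}_4) \rightarrow H^0(\Spec R[t],\ca{K}_4)
\]
is not surjective.
\end{thm}

Finally, as in \cite{SCHAEPPI}, bilinear forms behave in a special way at the prime $2$. Write $W(R)$ for the Witt ring of unimodular symmetric bilinear forms. If $2$ is invertible, then $W(R) \rightarrow W(\Frac R)$ is injective for regular local rings which contain a field \cite{BGPW} or have dimension at most four \cite{BALMER_WALTER}. The hypothesis on $2$ cannot be dropped from the second result.

\begin{thm}\label{thm:Witt}
Let $R$ be the localization of $\Z[x,y,z] \slash (xy+z^2-2)$ at $(x,y,z)$, a regular local ring of dimension three. The form with Gram matrix $\bigl(\begin{smallmatrix} xz & 1 \\ 1 & yz \end{smallmatrix}\bigr)$ is a nonzero element of the kernel of $W(R) \rightarrow W(\Frac R)$.
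\end{thm}

These theorems have definite limits. They say nothing about Gersten's conjecture for discrete valuation rings or with rational coefficients, and nothing about the Bass--Quillen conjecture for projective modules. We also have no counterexample to Bloch's formula which is projective over $\Z$.

Here is how the article is organized. In \S \ref{section:symbols} we recall Dennis--Stein symbols and the classical method of detecting them by derivations.

In \S \ref{section:class} we introduce the element on which everything rests. Let $q$ be a power of $p$, let $w=1-u^{q/p}$, and suppose that $xy=\Phi_q(u)$. Then $1-xyw=u^q$, and we put
\[
\kappa=\langle x,yw \rangle \cdot \{-u\} \in K_3.
\]
Once $x$ is inverted, this equals $q\{x,u,-u\}=0$. However, its logarithmic derivative is a nonzero torsion form. This gives Theorem~\ref{thm:Gersten}(i) and Theorem~\ref{thm:homotopy_invariance}. To our knowledge, the idea of exploiting a root of unity which exists only along a divisor is due to Feld \cite{FELD}. The factor $\{-u\}$ is what turns a class that is generically divisible by $q$ into one that is generically zero.

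In \S \ref{section:quadrics} we move the defect to higher codimension by adding terms $x_i y_i$ to the equation. The model for this step is Swan's theorem (see \cite[Theorem~3.6]{WEIBEL_ANALYTIC} and \cite[\S 1]{SCHAEPPI}), which transports nonzero $NK$-groups from $A \slash \alpha$ to $A[x,y] \slash (xy-\alpha)$.

In \S \ref{section:Bloch} we give two ways of turning $\kappa$ into a class in higher cohomology. The first spreads its support over a union of coordinate hyperplanes. The second multiplies it by units depending on a coherent cohomology class. Theorem~\ref{thm:Witt} is proved in \S \ref{section:Witt}.

All rings are commutative, and cohomology is taken in the Zariski topology. Hochschild homology and differential forms are taken over $\Z$. We write $K$-groups additively and use $A[u^{\pm}]$ for $A[u,u^{-1}]$. For a regular scheme, $\ca{N}_n \subseteq \ca{K}_n$ denotes the subsheaf of sections which vanish at all generic points. The map from $\ca{K}_n$ to the sheafified Gersten complex is zero on $\ca{N}_n$. Hence
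\begin{equation}\label{eqn:N_to_Chow}
\text{the composite } H^n(X,\ca{N}_n) \rightarrow H^n(X,\ca{K}_n) \rightarrow \CH^n(X) \text{ is zero.}
\end{equation}

\section{Symbols and derivations}\label{section:symbols}

For a unit $a$ of a ring $B$ we write $\{a\} \in K_1(B)$ for its class, and we write $\{a_1,\ldots,a_n\}$ for the product $\{a_1\} \cdots \{a_n\}$. The relation $\{a,-a\}=0$ holds in $K_2(B)$. Whenever $1-ab$ is a unit, there is a \emph{Dennis--Stein symbol} $\langle a,b \rangle \in K_2(B)$, natural in $B$. These symbols satisfy
\begin{enumerate}
\item[(D1)] $\langle a,b \rangle=-\langle b,a \rangle$;
\item[(D2)] $\langle a,b \rangle+\langle a,c \rangle=\langle a,b+c-abc \rangle$;
\item[(D3)] $\langle a,bc \rangle=\langle ab,c \rangle+\langle ac,b \rangle$;
\item[(D4)] $\langle a,b \rangle=\{a,1-ab\}$ if $a$ is a unit.
\end{enumerate}
See \cite[\S III.5]{WEIBEL_KBOOK}; we fix the overall sign of the symbols so that (D4) holds.

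The \emph{Dennis trace} is a natural homomorphism of graded rings
\[
\tr \colon K_{\ast}(B) \rightarrow \HH_{\ast}(B)
\]
with $\tr\{a\}=a^{-1}da$ in $\HH_1(B)=\Omega^1_B$. It comes from a multiplicative map of Zariski sheaves of spectra (see \cite[\S 8.4]{LODAY} and \cite{BGT}). We write $db_1 \cdots db_n \in \HH_n(B)$ for the product of the classes $db_i$. This product is alternating, and it is represented by the cycle
\begin{equation}\label{eqn:shuffle}
\textstyle\sum_{\sigma} \mathrm{sgn}(\sigma) \; 1 \otimes b_{\sigma(1)} \otimes \cdots \otimes b_{\sigma(n)}.
\end{equation}
If $B$ is a localization of a smooth $\Z$-algebra, these products induce an isomorphism $\Omega^n_B \cong \HH_n(B)$ by the Hochschild--Kostant--Rosenberg theorem.

\begin{lemma}\label{lemma:trace_of_symbol}
We have $\tr \langle a,b \rangle=-(1-ab)^{-1} da\, db$.
\end{lemma}

\begin{proof}
By naturality we may take $B=\Z[a,b,(1-ab)^{-1}]$. Then $\HH_2(B)=\Omega^2_B$ is free, so we may invert $a$. Now apply (D4).
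\end{proof}

\begin{lemma}\label{lemma:derivations}
Let $T$ be a $B$-algebra and let $\delta_1,\ldots,\delta_n \colon B \rightarrow T$ be derivations. There is a $B$-linear map $\psi \colon \HH_n(B) \rightarrow T$, compatible with localization, such that
\[
\psi(db_1 \cdots db_n)=\det \bigl(\delta_i(b_j)\bigr).
\]
There is also a natural $B$-linear map $\varepsilon \colon \HH_n(B) \rightarrow \Omega^n_B$ with
\[
\varepsilon(db_1 \cdots db_n)=n! \; db_1 \wedge \cdots \wedge db_n.
\]
\end{lemma}

\begin{proof}
Send $b_0 \otimes \cdots \otimes b_n$ to $b_0 \delta_1(b_1) \cdots \delta_n(b_n)$, respectively to $b_0 \, db_1 \wedge \cdots \wedge db_n$. Both maps vanish on Hochschild boundaries by the Leibniz rule. The formulas follow from \eqref{eqn:shuffle}.
\end{proof}

In particular, if $\ca{T}$ is a quasi-coherent algebra on a scheme $X$, then $n$ derivations $\ca{O}_X \rightarrow \ca{T}$ give a map of sheaves $\psi \tr \colon \ca{K}_n \rightarrow \ca{T}$.

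\begin{rmk}\label{rmk:partial_derivatives}
All our derivations arise as follows. Let $B$ be a localization of $\Z[X_1,\ldots,X_r] \slash f$ and let $B \rightarrow T$ be a ring homomorphism which sends $\partial f \slash \partial X_i$ to zero. Then $\partial \slash \partial X_i$ induces a derivation $B \rightarrow T$, which we denote by $\partial_{X_i}$.
\end{rmk}

\begin{lemma}\label{lemma:multiplication}
Let $X$ be a regular scheme and let $i \colon \Sigma \rightarrow X$ be the inclusion of a nowhere dense closed subset. Let $\sigma \in H^0(X,\ca{K}_3)$ be a section whose stalks outside $\Sigma$ vanish. Then $g \mapsto \sigma \cdot \{g\}$ induces a map of sheaves
\[
i_{\ast} i^{-1} \ca{O}_X^{\times} \rightarrow \ca{N}_4.
\]
\end{lemma}

\begin{proof}
The map $\ca{O}_X^{\times} \rightarrow \ca{K}_4$ is zero on all stalks outside $\Sigma$. It therefore takes values in $\ca{N}_4$, and it kills the kernel of the surjection $\ca{O}_X^{\times} \rightarrow i_{\ast} i^{-1} \ca{O}_X^{\times}$.
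\end{proof}

\section{A class in \texorpdfstring{$K_3$}{K3}}\label{section:class}

\begin{notation}\label{notation:cyclotomic}
Fix a prime $p$. Let $q=p$ if $p \geq 5$, and let $q=p^3$ otherwise. In $\Z[u]$ we put
\[
w \defl 1-u^{q/p} \quad \text{and} \quad \Phi \defl 1+u^{q/p}+\cdots+u^{(p-1)q/p}.
\]
Thus $\Phi$ is the $q$-th cyclotomic polynomial and $\Phi w=1-u^q$. We let
\[
P \defl \Z[u^{\pm},x,y] \slash (xy-\Phi) \quad \text{and} \quad \Lambda \defl \Z[u] \slash (\Phi,\Phi^{\prime}),
\]
and we write $P_{\m}$ for the localization of $P$ at $(p,u-1,x,y)$.
\end{notation}

We have $\Phi(1)=p$ and $\Phi \equiv (u-1)^{q-q/p} \bmod p$, so
\begin{equation}\label{eqn:Phi_is_p}
\Phi \equiv p \mod (p,u-1)^2.
\end{equation}
Consequently, let $S$ be a localization of a polynomial ring over $\Z[u]$ at a prime $\mathfrak{n}$ containing $p$ and $u-1$, and let $g \in \mathfrak{n}^2 S$. Then $S \slash (g-\Phi)$ is a ramified regular local ring. This applies to $P_{\m}$, which has dimension three.

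\begin{lemma}\label{lemma:Lambda}
The ring $\Lambda$ is a finite local ring with maximal ideal $(p,u-1)$. In $\Lambda$ we have $q=0$ and $(u-1)w \neq 0$.
\end{lemma}

\begin{proof}
Differentiating $\Phi w=1-u^q$ shows that $\Phi^{\prime} w=-qu^{q-1}$ in the cyclotomic ring $\Z[u] \slash \Phi$. Hence $q=0$ in $\Lambda$, and $\Lambda$ is a quotient of the discrete valuation ring at the unique prime above $p$.

Normalize the valuation so that $p$ has value $1$, and write $q=p^e$. The elements $w$, $u-1$, and $\Phi^{\prime}$ have values
\[
\frac{1}{p-1}, \quad \frac{1}{p^{e-1}(p-1)}, \quad \text{and} \quad e-\frac{1}{p-1}.
\]
It remains to see that $2 \slash (p-1)+1 \slash \bigl(p^{e-1}(p-1)\bigr)<e$. This holds for $e=1$ and $p \geq 5$, and it holds for $e=3$ and all $p$.
\end{proof}

In $P$ we have $1-xyw=u^q$, which is a unit. The following definition therefore makes sense.

\begin{dfn}\label{dfn:kappa}
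We put $\kappa \defl \langle x,yw \rangle \cdot \{-u\} \in K_3(P)$. The image of $\kappa$ in $K_3$ of a $P$-algebra is again denoted by $\kappa$.
\end{dfn}

Since $dw$ is a multiple of $du$, Lemma~\ref{lemma:trace_of_symbol} gives
\begin{equation}\label{eqn:trace_kappa}
\tr \kappa=-(1-xyw)^{-1} u^{-1} w \; dx\, dy\, du.
\end{equation}

\begin{prop}\label{prop:kappa_vanishes}
The element $\kappa$ vanishes in $K_3(P[x^{-1}])$ and in $K_3(P[y^{-1}])$.
\end{prop}

\begin{proof}
If $x$ is a unit, then (D4) gives $\kappa=\{x,u^q,-u\}=q\{x\} \cdot \{u,-u\}=0$. The second claim follows by symmetry once we know that $\langle x,yw \rangle=-\langle y,xw \rangle$. By (D3) and (D1) we have
\[
\langle x,yw \rangle=\langle \Phi,w \rangle+\langle xw,y \rangle=-\langle w,\Phi \rangle-\langle y,xw \rangle,
\]
so we need to show that $\langle w,\Phi \rangle=0$.

Put $a=u^{q/p}$ and $\sigma_k=1+a+\cdots+a^{k-1}$, so that $1-w\sigma_k=a^k$ and $\sigma_p=\Phi$. By (D2) we have $\langle w,\sigma_k \rangle+\langle w,1 \rangle=\langle w,\sigma_{k+1} \rangle$. Thus $\langle w,\Phi \rangle=p \langle w,1 \rangle$. Finally, (D3) with $b=c=1$ shows that $\langle w,1 \rangle=0$.
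\end{proof}

\begin{lemma}\label{lemma:support}
Let $R$ be a regular local $P$-algebra, essentially of finite type over $\Z$, in which $x \neq 0$. Suppose that the ideal $(p,x,y)$ is primary to the maximal ideal. Then $\kappa$ vanishes in $K_3(R_{\p})$ for every non-maximal prime $\p$.
\end{lemma}

\begin{proof}
One of $p$, $x$, $y$ is a unit in $R_{\p}$. For $x$ and $y$ we apply Proposition~\ref{prop:kappa_vanishes}. If $p$ is a unit, then $R_{\p}$ is a regular local ring essentially of finite type over $\mathbb{Q}$. By Quillen's theorem \cite[\S 7, Theorem~5.11]{QUILLEN}, its $K$-groups inject into those of $\Frac R$. There $x$ is a unit, so $\kappa$ vanishes.
\end{proof}

We can now prove the first part of Theorem~\ref{thm:Gersten}.

\begin{cit}[Theorem~\ref{thm:Gersten}(i)]
For each $n \geq 3$, there is a two-dimensional regular local ring $R$ of mixed characteristic $(0,p)$ such that neither $K_n(R) \rightarrow K_n(\Frac R)$ nor $K_n^M(R) \rightarrow K_n^M(\Frac R)$ is injective.
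\end{cit}

\begin{proof}
Let $R$ be the localization of
\[
\Z[u,x,s,s_4,\ldots,s_n] \slash (sx^q-\Phi)
\]
at the prime $(p,u-1,x)$. By \eqref{eqn:Phi_is_p}, it is regular of dimension two. We make it a $P$-algebra by setting $y=sx^{q-1}$. The element
\[
\kappa_n \defl \kappa \cdot \{s_4,\ldots,s_n\} \in K_n(R)
\]
vanishes over $\Frac R$ by Proposition~\ref{prop:kappa_vanishes}.

Let $T$ be the localization of $\Lambda[x,s,s_4,\ldots,s_n] \slash x^q$ at $(p,u-1,x)$. It is an $R$-algebra. The nonzero partial derivatives of $sx^q-\Phi$ are $qsx^{q-1}$, $x^q$, and $-\Phi^{\prime}$, and all three vanish in $T$. So we have derivations $\partial_x$, $\partial_s$, $\partial_u$, $\partial_{s_4},\ldots,\partial_{s_n} \colon R \rightarrow T$. Since $dx\,dy=x^{q-1}dx\,ds$, Lemma~\ref{lemma:derivations} and \eqref{eqn:trace_kappa} show that $\psi \tr \kappa_n$ is a unit multiple of $wx^{q-1}$. This is nonzero in $T$ by Lemma~\ref{lemma:Lambda}. Hence $\kappa_n \neq 0$.

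The group $K_2$ of a local ring is generated by Steinberg symbols \cite[\S III.5]{WEIBEL_KBOOK}, so $\langle x,yw \rangle$ has a preimage $\sigma \in K_2^M(R)$. Then $\sigma \cdot \{-u,s_4,\ldots,s_n\} \in K_n^M(R)$ maps to $\kappa_n$ and is therefore nonzero. By Matsumoto's theorem, $\sigma$ becomes $\{x,u^q\}$ in $K_2^M(\Frac R)$. The product thus vanishes in $K_n^M(\Frac R)$.
\end{proof}

\begin{rmk}
The ring $T$ is artinian, so the derivations extend to the completion of $R$. The same element therefore gives a counterexample over a complete regular local ring.
\end{rmk}

\begin{cit}[Theorem~\ref{thm:homotopy_invariance}]
For each prime $p$, there is a three-dimensional regular local ring $R$ of mixed characteristic $(0,p)$ such that $H^0(\Spec R,\ca{K}_4) \rightarrow H^0(\Spec R[t],\ca{K}_4)$ is not surjective.
\end{cit}

\begin{proof}
Let $R=P_{\m}$ and let $\Sigma \subseteq \Spec R[t]$ be the fiber over the closed point. By Lemma~\ref{lemma:support}, the stalks of $\kappa$ outside $\Sigma$ vanish. The function $1+(u-1)t$ is invertible near $\Sigma$. Lemma~\ref{lemma:multiplication} thus gives a section
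\[
\theta=\kappa \cdot \{1+(u-1)t\} \in H^0(\Spec R[t],\ca{K}_4).
\]
Its restriction to $t=0$ is zero. If it came from $\Spec R$, it would therefore be zero.

Map $R[t]$ to $\Lambda[t]$ by sending $x$ and $y$ to $0$. Remark~\ref{rmk:partial_derivatives} provides derivations $\partial_x$, $\partial_y$, $\partial_u$, and $\partial_t$. By \eqref{eqn:trace_kappa}, the resulting map of sheaves sends $\theta$ to a unit multiple of $(u-1)w \in \Lambda[t]$. This is nonzero by Lemma~\ref{lemma:Lambda}.
\end{proof}

\section{The Gersten complex of a quadric}\label{section:quadrics}

To show that a cycle in a Gersten complex is not a boundary, we map it to coherent cohomology. This can be done wherever the scheme is smooth over $\Z$.

\begin{lemma}\label{lemma:Gersten_to_Cousin}
Let $U$ be a noetherian scheme which is covered by spectra of localizations of smooth $\Z$-algebras. The Dennis trace induces homomorphisms
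\[
\tau \colon H^j\bigl(G_n^{\bullet}(U)\bigr) \rightarrow H^j(U,\Omega^n_U)
\]
with the following properties.
\begin{enumerate}
\item[(a)] For $j=0$, the composite with $K_n(U) \rightarrow H^0\bigl(G_n^{\bullet}(U)\bigr)$ is the trace.
\item[(b)] Let $Z \subseteq U$ be an integral closed subscheme which lies in an affine open $U_0$ and is defined there by a regular sequence $x_1,\ldots,x_j$. Let $\lambda \in K_{n-j}(U_0)$. Then $\tau$ sends the class of the cycle $\lambda \vert_{k(Z)}$ to the image of
\[
\pm \Bigl[ \frac{\tr (\lambda) \wedge dx_1 \wedge \cdots \wedge dx_j}{x_1 \cdots x_j} \Bigr] \in H^j_Z(U,\Omega^n_U).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Filter $K$ and $\HH$ by codimension of support. The trace induces a map between the $E_1$-pages. For $\xi \in U^{(c)}$, consider the homotopy groups in degree $n-c$ of the sections with support in $\xi$ over the local scheme at $\xi$.

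For $K$-theory, this group is $K_{n-c}\bigl(k(\xi)\bigr)$ by localization and d\'evissage, and these groups form the Gersten complex \cite[\S 7.5]{QUILLEN}. The homotopy sheaves of $\HH$ are the locally free sheaves $\Omega^i_U$, whose local cohomology at $\xi$ is concentrated in degree $c$. So for $\HH$ the group in question is $H^c_{\xi}(\Omega^n_U)$. These groups form the Cousin complex of $\Omega^n_U$, which computes $H^{\ast}(U,\Omega^n_U)$ since $U$ is Cohen--Macaulay \cite[Chapter~IV]{HARTSHORNE}. This defines $\tau$, and (a) holds by construction.

In (b), d\'evissage identifies $\lambda \vert_{k(Z)}$ with the image of the product of $\lambda$ and the class of the Koszul complex of $x_1,\ldots,x_j$ in $K_0$ with support in $Z$. Up to sign, the Koszul class is the product of the boundaries of the elements $\{x_i\} \in K_1(U_0[x_i^{-1}])$. The trace commutes with products and boundaries, and $\tr\{x_i\}=dx_i \slash x_i$. This gives the formula.
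\end{proof}

\begin{cit}[Theorem~\ref{thm:Gersten}(ii)]
For each $j \geq 0$, there is a regular local ring $R$ of mixed characteristic $(0,p)$ and dimension $2j+5$ such that $K_{j+4}(R) \rightarrow G_{j+4}^{\bullet}(\Spec R)$ is not exact at the term of codimension $j$.
\end{cit}

\begin{proof}
Put $n=j+4$. Let $R$ be the localization of
\[
\Z[u,x,y,x_0,y_0,\ldots,x_j,y_j] \slash \bigl(xy+\textstyle\sum_{i=0}^j x_i y_i-\Phi\bigr)
\]
at the maximal ideal generated by $p$, $u-1$, and the remaining variables. By \eqref{eqn:Phi_is_p}, it is regular of dimension $2j+5$, and $x_0,\ldots,x_j$ are part of a regular system of parameters. We construct a cycle, define an invariant which vanishes on boundaries, and evaluate it on the cycle.

\textbf{Step 1.} The element $1-xyw$ is a unit of the local ring $R$. So we can form
\[
\tilde{\kappa} \defl \langle x,yw \rangle \cdot \{-u\} \in K_3(R).
\]
Its trace is given by the right hand side of \eqref{eqn:trace_kappa}. Let $Z=V(x_1,\ldots,x_j)$ and $W=V(x_0,\ldots,x_j)$, and put
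\[
\gamma \defl \tilde{\kappa} \cdot \{x_0\} \in K_4\bigl(k(Z)\bigr) \subseteq G^j_n(\Spec R).
\]
The only prime divisor of $Z$ along which $\gamma$ can have a boundary is $W$, and there the boundary is $\pm \tilde{\kappa} \vert_{k(W)}$. But $W$ is the spectrum of a localization of $P[y_0,\ldots,y_j]$, and $\tilde{\kappa}$ restricts to $\kappa$ on it. By Proposition~\ref{prop:kappa_vanishes}, the boundary is zero. Thus $\gamma$ is a cycle.

\textbf{Step 2.} Let $U=\Spec R \setminus W$. Where $x_i$ is invertible, we can solve the equation for $y_i$. Hence Lemma~\ref{lemma:Gersten_to_Cousin} applies to $U$.

Let $T$ be the localization of $\Lambda[x_0,\ldots,x_j]$ at $(p,u-1,x_0,\ldots,x_j)$. We make it an $R$-algebra by sending $x$, $y$, and all $y_i$ to $0$. Remark~\ref{rmk:partial_derivatives} gives $n$ derivations
\[
\partial_x,\; \partial_y,\; \partial_u,\; \partial_{x_0},\ldots,\partial_{x_j} \colon R \rightarrow T.
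\]
By Lemma~\ref{lemma:derivations} we get an $R$-linear map $\psi \colon \HH_n(R) \rightarrow T$. On $U$ it induces a map $\Omega^n_U \rightarrow \ca{T}$, where $\ca{T}$ is the sheaf associated to $T$. Consider the composite
\[
\rho \colon H^j\bigl(G_n^{\bullet}(\Spec R)\bigr) \rightarrow H^j(U,\Omega^n_U) \rightarrow H^j(U,\ca{T}) \rightarrow H^{j+1}_{(x_0,\ldots,x_j)}(T),
\]
whose first map is restriction to $U$ followed by $\tau$. If $j=0$, then $\rho$ vanishes on the image of $K_4(R)$. Indeed, by Lemma~\ref{lemma:Gersten_to_Cousin}(a) such a class is sent to the image of $T$ in $H^0(U,\ca{T})=T[x_0^{-1}]$. So for every $j$ it suffices to show that $\rho(\gamma) \neq 0$.

\textbf{Step 3.} The closed subscheme $Z \cap U$ lies in $U_0=\Spec R[x_0^{-1}]$. Apply Lemma~\ref{lemma:Gersten_to_Cousin}(b) with $\lambda=\tilde{\kappa} \cdot \{x_0\}$. We find that the image of $\gamma$ in $H^j(U,\Omega^n_U)$ is represented by the top degree \v{C}ech cochain
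\[
\pm \tr(\tilde{\kappa}) \wedge \dlog x_0 \wedge \cdots \wedge \dlog x_j
\]
for the cover of $U$ by the open sets $x_i \neq 0$. It follows that
\[
\rho(\gamma)=\pm \Bigl[ \frac{u^{-1}w}{x_0 \cdots x_j} \Bigr].
\]
Since $\Lambda$ is artinian, $H^{j+1}_{(x_0,\ldots,x_j)}(T)$ is the free $\Lambda$-module on the monomials in $x_0,\ldots,x_j$ with all exponents negative. As $w \neq 0$ in $\Lambda$, we conclude that $\rho(\gamma) \neq 0$.
\end{proof}

\section{Bloch's formula}\label{section:Bloch}

In this section we assume that $p \geq 5$. Thus $q=p$ and $w=1-u$. We put $v=u-1$, so that $w=-v$ and $\Phi \equiv v^{p-1} \bmod p$.

For the first construction, fix integers $n \geq 3$ and $a \geq 1$, assume that $p>n$, and let $m=a+2$. Put $h=t_1 \cdots t_m$ and
\[
B \defl \Z[\tfrac{1}{2}][u^{\pm},s_4^{\pm},\ldots,s_n^{\pm},t_1,\ldots,t_m,z] \slash (z^2-h^2-\Phi).
\]
This is a $P$-algebra via $x=z-h$ and $y=z+h$. We let $B^{\prime} \defl B \otimes_P P_{\m}$. We write $X$ and $X^{\prime}$ for the complements of $V(t_1,\ldots,t_m)$ in $\Spec B$ and $\Spec B^{\prime}$.

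\begin{lemma}\label{lemma:B_regular}
The ring $B$ is regular, and the open set $h \neq 0$ is dense in $\Spec B$.
\end{lemma}

\begin{proof}
At a prime not containing $z$, the derivative of the equation with respect to $z$ is a unit. At a prime not containing $h$, the derivative with respect to $t_1$ is a unit. At a prime containing both, the equation is congruent to $-\Phi$ modulo the square of the maximal ideal of the ambient local ring. There $\Phi$ is a regular parameter, because $\Z[u] \slash \Phi$ is regular. This proves regularity. The equation is monic in $z$, so $h$ is a nonzerodivisor in $B$, which gives the second claim.
\end{proof}

\begin{prop}\label{prop:Cech_class}
There is a class in $H^a(X,\ca{N}_n)$ whose image in $H^a(X^{\prime},\ca{K}_n)$ is nonzero.
\end{prop}

\begin{proof}
For a nonempty subset $J \subseteq \{1,\ldots,m\}$, let $X_J \subseteq X$ be the affine open set on which the $t_i$ with $i \in J$ are invertible. Define $X^{\prime}_J$ in the same way. We use the alternating \v{C}ech complexes of the covers by the $X_{\{i\}}$ and the $X^{\prime}_{\{i\}}$. Cochains of degree $a$ are indexed by the subsets with $m-1$ elements.

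\textbf{Step 1.} Let $\kappa_n=\kappa \cdot \{s_4,\ldots,s_n\} \in K_n(B)$. At a point where $h$ is invertible, so is $y-x=2h$, and hence one of $x$ and $y$ is a unit. By Proposition~\ref{prop:kappa_vanishes}, the stalk of $\kappa_n$ at such a point is zero. So $\kappa_n$ is a section of $\ca{N}_n$, and this section vanishes on $X_{\{1,\ldots,m\}}$. The cochain $c$ given by
\[
c_J=\kappa_n \quad \text{for } J=\{2,\ldots,m\} \qquad \text{and} \qquad c_J=0 \quad \text{otherwise}
\]
is therefore a cocycle. It defines a class in $H^a(X,\ca{N}_n)$.

We will show that the image of this class under $\varepsilon \tr \colon \ca{K}_n \rightarrow \Omega^n$ is nonzero in $H^a(X^{\prime},\Omega^n)$. This group is computed by the \v{C}ech complex.

\textbf{Step 2.} For each nonempty \emph{proper} subset $J$ we define an additive map
\[
\varphi_J \colon \Omega^n(X^{\prime}_J) \rightarrow \F_p.
\]
Let
\[
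L_J=\F_p[v,s_4^{\pm},\ldots,s_n^{\pm},t_1,\ldots,t_m,z][t_i^{-1} \mid i \in J]
\]
and let $C_J=L_J \slash (v^3,\, h^3,\, z^2-h^2)$. In $C_J$ we have $\Phi=v^{p-1}=0$, and the elements $v$, $x$, $y$ are nilpotent. So there is a ring homomorphism $\ca{O}(X^{\prime}_J) \rightarrow C_J$.

The vector space $\Omega^n_{L_J}$ has a basis consisting of monomial forms. Let $\varphi_J$ be the coefficient of
\[
\omega_0=v \, t_2 \cdots t_m \; dv \wedge dz \wedge dt_1 \wedge \dlog s_4 \wedge \cdots \wedge \dlog s_n.
\]
We claim that $\varphi_J$ factors through $\Omega^n_{C_J}$. This means that it vanishes on the ideal of $\Omega^{\ast}_{L_J}$ generated by $v^3$, $h^3$, $z^2-h^2$, and their differentials.

The form $\omega_0$ has degree $2$ in $v$ and $dv$, so multiples of $v^3$ and $d(v^3)$ do not contribute. Now choose an index $i \notin J$. Grade $\Omega^{\ast}_{L_J}$ by giving degree $1$ to $z$, $dz$, $t_i$, $dt_i$ and degree $0$ to all other variables and their differentials. Since $t_i$ is not inverted, this grading is nonnegative. The form $\omega_0$ has degree $2$, so multiples of $h^3$ and $d(h^3)$ do not contribute. The remaining elements of degree $2$ in the ideal have the form
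\[
(z^2-h^2)\alpha+2(z\,dz-h\,dh) \wedge \beta
\]
with $\alpha$ and $\beta$ of degree $0$. Such $\alpha$ and $\beta$ involve neither $z$ nor $dz$. So each monomial of this expression has degree $0$ or $2$ in $z$ and $dz$, whereas $\omega_0$ has degree $1$ in them. This proves the claim.

By construction, the maps $\varphi_J$ are compatible with restriction from $J$ to any larger proper subset.

\textbf{Step 3.} For a cochain $b$ of degree $a$ with values in $\Omega^n$, put
\[
\varphi(b) \defl \sum_{i=1}^m (-1)^i \varphi_{J_i}(b_{J_i}), \quad \text{where } J_i=\{1,\ldots,m\} \setminus \{i\}.
\]
Then $\varphi$ vanishes on coboundaries. Indeed, by compatibility, the component of a cochain of degree $a-1$ at the complement of $\{i,i^{\prime}\}$ contributes twice, with opposite signs.

On the other hand, $dx \wedge dy=2\,dz \wedge dh$, so \eqref{eqn:trace_kappa} gives
\[
\varepsilon \tr \kappa_n=2 \cdot n! \cdot u^{-p-1} v \; dz \wedge dh \wedge dv \wedge \dlog s_4 \wedge \cdots \wedge \dlog s_n.
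\]
The coefficient of $dt_1$ in $dh$ is $t_2 \cdots t_m$, and $u \equiv 1 \bmod v$. It follows that $\varphi(\varepsilon \tr c)=\pm 2 \cdot n!$. This is nonzero in $\F_p$ since $p>n \geq 3$.
\end{proof}

\begin{lemma}\label{lemma:Chow_group_vanishes}
We have $\CH^n(X^{\prime})=0$.
\end{lemma}

\begin{proof}
It suffices to show that $\CH^n(\Spec B^{\prime})=0$. Write $R=P_{\m}$, and let $h_0=(y-x) \slash 2$, a regular parameter of $R$. Then
\[
B^{\prime}=R[s_4^{\pm},\ldots,s_n^{\pm},t_1,\ldots,t_m] \slash (t_1 \cdots t_m-h_0).
\]
Stratify $\Spec B^{\prime}$ by the set $I$ of indices $i$ with $t_i=0$. The stratum $S_I$ has codimension $\lvert I \rvert$. It is a split torus over $R[h_0^{-1}]$ if $I=\varnothing$, and a split torus over $R \slash h_0$ otherwise. The Chow groups of a split torus are quotients of those of its base.

The ring $R[h_0^{-1}]$ has dimension two, so $\CH^n(S_{\varnothing})=0$. The ring $R \slash h_0$ is regular local of dimension two. It is factorial, and its closed point is a principal divisor on a regular curve, so its Chow groups vanish in positive codimension. By the localization sequence, $\CH^n(\Spec B^{\prime})$ is generated by the closures $V(t_i \mid i \in I)$ of the strata with $\lvert I \rvert=n$. Choose $i_0 \in I$. This closure is the divisor of $t_{i_0}$ on the integral scheme $V(t_i \mid i \in I \setminus \{i_0\})$, so its class is zero.
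\end{proof}

For the second construction, let $V$ be the discrete valuation ring $\Z[s,r,r^{\prime}]_{(p)}$, and let $k=\F_p(s,r,r^{\prime})$ be its residue field. Use homogeneous coordinates $(u:x:b:c)$ on $\mathbb{P}^3_V$, and write $\Phi(u,c)$ for the homogenization of $\Phi$. Let $S \subseteq \mathbb{P}^3_V$ be the hypersurface
\[
x \cdot G=\Phi(u,c) \cdot Q,
\]
where
\[
G=b^p+sx^{p-1}c+rx^p \quad \text{and} \quad Q=c^2+r^{\prime}(u-c)^2.
\]
Let $\xi$ be the point $(1:0:0:1)$ of the special fiber.

\begin{lemma}\label{lemma:S_regular}
The scheme $S$ is regular and flat over $V$.
\end{lemma}

\begin{proof}
The equation is not divisible by $p$, which gives flatness. Since $S$ is proper over $V$, it suffices to check regularity along the special fiber. Note that $S$ is a localization of the hypersurface with the same equation in $\mathbb{P}^3 \times \mathbb{A}^3$ over $\Z$. Where $x \neq 0$ we can solve the equation for $r$. Where $\Phi(u,c)(u-c) \neq 0$ we can solve it for $r^{\prime}$. So $S$ is regular at such points.

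At the remaining points of the special fiber we have $x=0$ and $u=c$. If $b \neq 0$ at such a point, then the derivative of the equation with respect to $x$ is a unit. Otherwise the point is $\xi$. There $xG-\Phi Q$ is congruent to $-p$ modulo the square of the maximal ideal, by \eqref{eqn:Phi_is_p}.
\end{proof}

Let $Y \subseteq \mathbb{P}^5$ be the Fermat hypersurface of degree $6$ over $\Z_{(p)}$. It is smooth, and $H^4(Y_{\F_p},\ca{O}) \neq 0$.

\begin{prop}\label{prop:projective_class}
There is a class in $H^4(S \times Y,\ca{N}_4)$ whose image in the group $H^4(S \times Y,\ca{K}_4)$ is nonzero. Here the product is taken over $\Z_{(p)}$.
\end{prop}

\begin{proof}
We work in the chart $c=1$. The local ring $R=\ca{O}_{S,\xi}$ is a $P$-algebra via $y=G \slash Q$. A prime containing $p$, $x$, and $y$ contains $b$ and $v$, so Lemma~\ref{lemma:support} applies to $R$. Extend $\kappa$ to a section of $\ca{K}_3$ near $\xi$. Its support is closed and contains no proper generization of $\xi$. After shrinking the neighbourhood, the support is thus contained in $\{\xi\}$. We extend $\kappa$ by zero to $S$ and pull it back to $S \times Y$. The result vanishes outside $\Sigma=\{\xi\} \times Y=Y_k$.

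Write $i$ for the inclusion of $\Sigma$. The scheme $Y$ is covered by the five affine open sets $Y_0,\ldots,Y_4$ on which one of the first five coordinates is invertible. Choose a function $g$ on their intersection whose reduction modulo $p$ represents a nonzero class $[g] \in H^4(Y_{\F_p},\ca{O})$. Since $b$ vanishes at $\xi$, the function $1+bg$ is a \v{C}ech cochain of top degree for the sheaf $i^{-1} \ca{O}^{\times}$ on $\Sigma$. It therefore defines a class in $H^4(\Sigma,i^{-1} \ca{O}^{\times})$. By Lemma~\ref{lemma:multiplication}, we obtain a class $\theta \in H^4(S \times Y,\ca{N}_4)$, represented by $\kappa \cdot \{1+bg\}$.

Let $T=k[v,x] \slash (v^2,x^p)$, and map $R$ to $T$ by sending $b$ to $0$. The partial derivatives of $xG-\Phi Q$ with respect to $x$, $s$, $u$, and $b$ are congruent modulo $p$ to
\[
b^p+rx^p, \quad x^p, \quad -\partial(v^{p-1}Q) \slash \partial v, \quad \text{and} \quad 0.
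\]
All of them vanish in $T$, since $p \geq 5$. So we have derivations $\partial_x$, $\partial_s$, $\partial_u$, $\partial_b \colon R \rightarrow T$. Extending them $\ca{O}_Y$-linearly gives derivations from $\ca{O}_{S \times Y}$ to the quasi-coherent algebra $\ca{T}=i_{\ast}(T \otimes_{\F_p} \ca{O}_{Y_{\F_p}})$. We thus get a map of sheaves $\psi \tr \colon \ca{K}_4 \rightarrow \ca{T}$.

Evaluate the four derivations on the functions $x$, $y$, $u$, $bg$. Each of $x$, $u$, and $bg$ is killed by all but one of them, with nonzero values $1$, $1$, and $g$. Moreover, $\partial_s(y)=x^{p-1}$ in $T$. The determinant is therefore $\pm x^{p-1}g$. By \eqref{eqn:trace_kappa} and since $v^2=0$, it follows that
\[
\psi \tr \bigl(\kappa \cdot \{1+bg\}\bigr)=\pm vx^{p-1}g.
\]
Hence $\theta$ maps to $\pm vx^{p-1} \otimes [g]$ in
\[
H^4(S \times Y,\ca{T})=T \otimes_{\F_p} H^4(Y_{\F_p},\ca{O}),
\]
which is nonzero.
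\end{proof}

We now have everything needed for the main theorem.

\begin{cit}[Theorem~\ref{thm:Bloch}]
Let $n \geq 3$.
\begin{enumerate}
\item[(i)] There is a regular quasi-affine scheme $X$ of finite type over $\Z$ such that $H^n(X,\ca{K}_n) \rightarrow \CH^n(X)$ is not injective.
\item[(ii)] There is a regular scheme $X$, essentially of finite type over $\Z$, with $\CH^n(X)=0$ and $H^n(X,\ca{K}_n) \neq 0$.
\item[(iii)] There is a regular scheme $X$, projective and flat over a discrete valuation ring, such that $H^4(X,\ca{K}_4) \rightarrow \CH^4(X)$ is not injective.
\end{enumerate}
\end{cit}

\begin{proof}
Choose a prime $p>n$ and take $a=n$ in the first construction. The schemes $X$ and $X^{\prime}$ are regular by Lemma~\ref{lemma:B_regular}. The class of Proposition~\ref{prop:Cech_class} is nonzero in $H^n(X,\ca{K}_n)$, since it is nonzero on $X^{\prime}$. It maps to zero in $\CH^n(X)$ by \eqref{eqn:N_to_Chow}. This proves (i). The scheme $X^{\prime}$ proves (ii) by Lemma~\ref{lemma:Chow_group_vanishes}.

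The scheme $S \times Y$ is smooth and projective over $S$. By Lemma~\ref{lemma:S_regular}, it is regular, and it is projective and flat over $V$. So (iii) follows from Proposition~\ref{prop:projective_class} and \eqref{eqn:N_to_Chow}.
\end{proof}

For $n=3$ and $p=5$, the scheme in (i) is the seven-dimensional hypersurface
\[
z^2-(t_1 t_2 t_3 t_4 t_5)^2=1+u+u^2+u^3+u^4
\]
over $\Z[\frac{1}{2}][u^{\pm}]$, with the locus $t_1=\cdots=t_5=0$ removed.

\section{Symmetric bilinear forms}\label{section:Witt}

Recall from \cite[Chapter~I]{MILNOR_HUSEMOLLER} that a unimodular symmetric bilinear space $M$ is \emph{split} (or metabolic) if it has a direct summand $L$ with $L=L^{\perp}$. Two spaces define the same element of the Witt ring if they become isomorphic after adding split spaces. To detect the class in Theorem~\ref{thm:Witt}, we use a variant of the invariant $\langle a \rangle \mapsto a \otimes a^{-1}$ for fields of characteristic $2$ (compare \cite{KATO}).

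\begin{lemma}\label{lemma:Witt_invariant}
Let $(C,\mathfrak{n})$ be a local $\F_2$-algebra with residue field $\F_2$ in which every element of $\mathfrak{n}$ has square zero. For a unimodular symmetric bilinear space $(M,\beta)$ over $C$, with basis $(e_i)$ and $\beta$-dual basis $(e_i^{\ast})$, put
\[
\chi(M,\beta)=\sum_i \beta(e_i,e_i) \otimes \beta(e_i^{\ast},e_i^{\ast}) \in C \otimes_{\F_2} C.
\]
This defines a homomorphism $\chi \colon W(C) \rightarrow C \otimes_{\F_2} C$.
\end{lemma}

\begin{proof}
The function $f(e)=\beta(e,e)$ is additive since $2=0$, and it satisfies $f(ce)=c^2 f(e)$. It therefore induces an $\F_2$-linear map $M \slash \mathfrak{n}M \rightarrow C$. The tensor $\sum_i e_i \otimes e_i^{\ast}$ in the tensor square of $M \slash \mathfrak{n}M$ does not depend on the basis, and $\chi(M,\beta)$ is its image under $f \otimes f$. So $\chi$ is well defined, and it is additive for orthogonal sums.

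Suppose that $L=L^{\perp}$ is a direct summand. Choose a basis of $M$ which extends a basis of $L$. For each $i$, either $e_i \in L$, or $e_i^{\ast} \in L^{\perp}=L$. As $f$ vanishes on $L$, each term of $\chi(M,\beta)$ is zero.
\end{proof}

\begin{cit}[Theorem~\ref{thm:Witt}]
Let $R$ be the localization of $\Z[x,y,z] \slash (xy+z^2-2)$ at $(x,y,z)$, a regular local ring of dimension three. The form with Gram matrix $\bigl(\begin{smallmatrix} xz & 1 \\ 1 & yz \end{smallmatrix}\bigr)$ is a nonzero element of the kernel of $W(R) \rightarrow W(\Frac R)$.
\end{cit}

\begin{proof}
The equation does not lie in $(2,x,y,z)^2$, so $R$ is regular. The determinant $xyz^2-1$ is a unit, so the form is unimodular. Its value on the vector $(-y,z)$ is $yz(xy-2+z^2)=0$. A binary space over a field with a nonzero isotropic vector is split, so the class vanishes in $W(\Frac R)$.

The ring $C=\F_2[x,y,z] \slash (x^2,y^2,z^2,xy)$ is a quotient of $R$, and it satisfies the hypotheses of Lemma~\ref{lemma:Witt_invariant}. Modulo the maximal ideal of $C$, the dual basis of $(e_1,e_2)$ is $(e_2,e_1)$. The invariant of our form is therefore
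\[
\chi=xz \otimes yz+yz \otimes xz.
\]
This is nonzero, because $xz$ and $yz$ are linearly independent in $C$.
\end{proof}

\begin{thebibliography}{BGPW02}

\bibitem[BGPW02]{BGPW}
P.~Balmer, S.~Gille, I.~Panin, and C.~Walter, \emph{The Gersten conjecture for Witt groups in the equicharacteristic case}, Doc. Math. \textbf{7} (2002), 203--217.

\bibitem[BW02]{BALMER_WALTER}
P.~Balmer and C.~Walter, \emph{A Gersten--Witt spectral sequence for regular schemes}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{35} (2002), 127--152.

\bibitem[Blo74]{BLOCH}
S.~Bloch, \emph{$K_2$ and algebraic cycles}, Ann. of Math. (2) \textbf{99} (1974), 349--379.

\bibitem[BGT14]{BGT}
A.~J. Blumberg, D.~Gepner, and G.~Tabuada, \emph{Uniqueness of the multiplicative cyclotomic trace}, Adv. Math. \textbf{260} (2014), 191--232.

\bibitem[Fel26]{FELD}
N.~Feld, \emph{Finite-coefficient Gersten injectivity fails in ramified mixed characteristic}, preprint, 2026, arXiv:2608.05005.

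\bibitem[Ger73]{GERSTEN}
S.~M. Gersten, \emph{Some exact sequences in the higher $K$-theory of rings}, Algebraic $K$-theory I, Lecture Notes in Math., vol. 341, Springer, 1973, pp.~211--243.

\bibitem[Gil05]{GILLET}
H.~Gillet, \emph{$K$-theory and intersection theory}, Handbook of $K$-theory, vol.~1, Springer, 2005, pp.~235--293.

\bibitem[GL87]{GILLET_LEVINE}
H.~Gillet and M.~Levine, \emph{The relative form of Gersten's conjecture over a discrete valuation ring: the smooth case}, J. Pure Appl. Algebra \textbf{46} (1987), 59--71.

\bibitem[Har66]{HARTSHORNE}
R.~Hartshorne, \emph{Residues and duality}, Lecture Notes in Math., vol.~20, Springer, 1966.

\bibitem[Kat82]{KATO}
K.~Kato, \emph{Symmetric bilinear forms, quadratic forms and Milnor $K$-theory in characteristic two}, Invent. Math. \textbf{66} (1982), 493--510.

\bibitem[Ker09]{KERZ}
M.~Kerz, \emph{The Gersten conjecture for Milnor $K$-theory}, Invent. Math. \textbf{175} (2009), 1--33.

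\bibitem[Lod98]{LODAY}
J.-L. Loday, \emph{Cyclic homology}, second ed., Grundlehren Math. Wiss., vol. 301, Springer, 1998.

\bibitem[MH73]{MILNOR_HUSEMOLLER}
J.~Milnor and D.~Husemoller, \emph{Symmetric bilinear forms}, Ergeb. Math. Grenzgeb., vol.~73, Springer, 1973.

\bibitem[Ope26]{OPENAI}
OpenAI, \emph{An integral counterexample to Gersten's conjecture}, preprint, September 2026, github.com/openai/math.

\bibitem[Pan03]{PANIN}
I.~A. Panin, \emph{The equicharacteristic case of the Gersten conjecture}, Proc. Steklov Inst. Math. \textbf{241} (2003), 154--163.

\bibitem[Qui73]{QUILLEN}
D.~Quillen, \emph{Higher algebraic $K$-theory. I}, Algebraic $K$-theory I, Lecture Notes in Math., vol. 341, Springer, 1973, pp.~85--147.

\bibitem[Sch23]{SCHAEPPI}
D.~Sch\"appi, \emph{Symplectic K-theory and a problem of Murthy}, preprint, 2023, arXiv:2311.03077.

\bibitem[She79]{SHERMAN}
C.~Sherman, \emph{$K$-cohomology of regular schemes}, Comm. Algebra \textbf{7} (1979), 999--1027.

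\bibitem[vdK76]{VAN_DER_KALLEN}
W.~van der Kallen, \emph{The $K_2$'s of a $2$-dimensional regular local ring and its quotient field}, Comm. Algebra \textbf{4} (1976), 677--679.

\bibitem[Wei80]{WEIBEL_ANALYTIC}
C.~A. Weibel, \emph{$K$-theory and analytic isomorphisms}, Invent. Math. \textbf{61} (1980), 177--197.

\bibitem[Wei13]{WEIBEL_KBOOK}
C.~A. Weibel, \emph{The $K$-book}, Graduate Studies in Mathematics, vol. 145, American Mathematical Society, 2013.

\end{thebibliography}

\end{document}
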